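\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\vol}{\mathrm{vol}}

\title{The mod $2$ Loewner inequality fails in all large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \emph{mod $2$ systole} of a Riemannian torus $T^n$ is the least length of a closed curve
that is nonzero in $H_1(T^n;\ZZ/2)$. Among flat metrics, the quotient
$(\mathrm{systole})^n/\mathrm{volume}$ is largest for a densest lattice, and by Loewner's theorem
no other metric does better when $n=2$.

We prove that for every $n\ge 73$ some smooth metric does better than all flat ones,
by a factor that grows exponentially with $n$.
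\end{abstract}

\section{Introduction}

\subsection{Statement of the result}

Loewner's theorem (see \cite{pu}) says that the hexagonal flat metric has the largest systole
among all metrics of given area on $T^2$. In dimension $n$, the optimal inequality for
\emph{flat} tori is
\begin{equation}\label{loewner}
\sys(g)^n\le \gamma_n^{n/2}\,\vol(g),
\end{equation}
where $\gamma_n$ is the Hermite constant. M.~Gromov \cite{gromov} proved an inequality of this
form for all metrics on $T^n$, with a much larger constant. Loewner's problem in dimension $n$
is to decide whether (\ref{loewner}) itself holds for all metrics. We refer to \cite{ck} and
\cite{katz} for background.

There is one such problem for each of the usual notions of systole: homotopical, stable, and
homological mod $2$. The three notions agree on flat tori, and on every Riemannian $2$-torus.
For the stable systole the answer is positive in all dimensions. This is a theorem of Gromov
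based on work of D.~Burago and S.~Ivanov (see \cite{bi}, \cite{bcik}).

This paper deals with the mod $2$ systole $\sys_2(g)$, the least length of a closed curve whose
class in $\pi_1(T^n)=\ZZ^n$ is not in $2\ZZ^n$. Put
$$
S_n=\sup_g\frac{\sys_2(g)^n}{\vol(g)},
$$
where $g$ ranges over the smooth Riemannian metrics on $T^n$. This is the quantity controlled by
L.~Guth's proof of the systolic inequality for tori, which gives $S_n\le(8n)^n$
(\cite{guth}, Theorem~3). To our knowledge, the only lower bounds available in high dimension
came from flat metrics. We show that these are far from optimal.

\begin{theo}\label{main}
Let $n\ge3$ and $m=\lfloor (n-1)/2\rfloor$. Then
$$
S_n\ \ge\ L_n:=\frac{\pi^m\,m!}{2^{2m+1}-1}.
$$
Consequently, for every $n\ge73$, and for every odd $n\ge 53$, there is a smooth metric $g$ on
$T^n$ with
$$
\frac{\sys_2(g)^n}{\vol(g)}>\gamma_n^{n/2}.
$$
Moreover $S_n\ge (1.18)^n\,\gamma_n^{n/2}$ for all sufficiently large $n$.
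\end{theo}

The Hermite constant is unknown in all these dimensions. The comparison is possible because our
metrics exceed the known \emph{upper} bounds for sphere packings: a flat torus with quotient
$L_n$ would give a packing of density $(\pi/4)^{n+o(n)}$, about $2^{-0.35n}$.

The same construction gives a statement valid in every dimension $n\ge 3$. Guth's theorem provides,
for $R<\sys_2(g)/2$, a ball of radius $R$ and volume at least $(4n)^{-n}R^n$. The last sentence
of \cite{guth} proposes the volume $\omega_n$ of the Euclidean unit ball as the sharp constant,
following a conjecture of Gromov about the homotopical systole. Under the mod $2$ hypothesis,
this constant is too large even on the torus.

\begin{theo}\label{balls}
For all $n\ge3$ and $R\in(0,\pi/2)$, there is a smooth metric $g$ on $T^n$ with
$\sys_2(g)\ge\pi$ in which every ball of radius $R$ has volume less than $\omega_nR^n$.
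\end{theo}

We do not control the lengths of the nonzero classes of $2\ZZ^n$. Thus we prove nothing about
the homotopical version of either problem.

\subsection{Outline of the proof}

Let $n$ be odd. The mod $2$ systole is measured by a map from $T^n$ to a product $P$ of $n$ real
projective spaces. In \ref{class} we check that $T^n$ is homologous in $P$ to a disjoint union of
$2^n-1$ copies of $\RP^n$. In Section~\ref{sing} we deform the torus onto these copies and onto
a polyhedron of dimension $n-1$. This gives a singular metric whose whole volume is carried by
$2^n-1$ round hemispheres. In high dimension a round $\RP^n$ has so little volume that all these
pieces together are smaller than any flat torus with the same systole (see \ref{compare}).
The metric is smoothed in \ref{smooth}, and even dimensions follow by taking a product with a circle.

Several ingredients have predecessors. That a systolic constant depends only on the image of the
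fundamental class in a classifying space is due to I.~Babenko \cite{babenko} and M.~Brunnbauer
\cite{brunnbauer}. Proposition~\ref{deform} is an instance of their method, for which we give a
direct proof. Lemma~\ref{polar} is the polarization identity in characteristic $2$. Toral classes
of elementary abelian $2$-groups were represented by manifolds of positive scalar curvature by
M.~Joachim \cite{joachim}. Finally, C.~Bavard's optimal Klein bottle \cite{bavard} is the classical
example of spherical pieces doing better than flat metrics.

\subsection{Notation}

We write $h$ for the metric of curvature $1$ on any real projective space. Its non-contractible
closed curves have length at least $\pi$. For $n=2m+1$, the volume of $(\RP^n,h)$ is
$$
\nu_n=\frac{\pi^{m+1}}{m!},\qquad\hbox{so that}\qquad L_n=\frac{\pi^n}{(2^n-1)\nu_n}.
$$
We denote by $b_n(R)$ the volume of a ball of radius $R$ in $(\RP^n,h)$. This function is
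uniformly continuous on $[0,\infty)$, and $b_n(R)<\omega_nR^n$ for $R>0$ and $n\ge2$.
Homology has integer coefficients unless otherwise stated.

\section{Flat tori and projective spaces}

\subsection{Flat tori}

A shortest nonzero vector of a lattice is primitive. Hence $\sys_2=\sys$ for a flat torus, and
the maximum of $\sys_2^n/\vol$ over flat metrics is $\gamma_n^{n/2}$. We use two classical
estimates (see \cite{cs}). The first, due to H.~F.~Blichfeldt \cite{blichfeldt}, holds for all $n$:
\begin{equation}\label{blich}
\gamma_n^{n/2}\le B_n:=\Big(\frac2\pi\Big)^{n/2}\,\Gamma\Big(2+\frac n2\Big).
\end{equation}
The second follows from the packing bound of G.~Kabatiansky and V.~Levenshtein \cite{kl}:
\begin{equation}\label{KL}
\gamma_n\le 1.75\,\frac{n}{2\pi e}\qquad\hbox{for all sufficiently large $n$.}
\end{equation}

\subsection{The torus as a sum of projective spaces}\label{class}

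\emph{From here to the end of Section~\ref{sing}, $n$ is odd and $n\ge3$.}

Fix projective subspaces $\RP^1\subset\RP^{n-1}\subset\RP^n\subset\RP^{n+1}$ and a point
$o\in\RP^{n+1}\setminus\RP^n$. Let
$$
P=(\RP^{n+1})^n,\qquad V=\pi_1(P)=(\ZZ/2)^n,
$$
and let $p_1,\dots,p_n$ be the projections of $P$ onto its factors. The inclusion
$$
j:T^n=(\RP^1)^n\longrightarrow P
$$
induces reduction mod $2$ on fundamental groups. For each nonzero $v=(v_1,\dots,v_n)\in V$,
define an embedding $j_v:\RP^n\to P$ by
$$
p_i\big(j_v(x)\big)=\begin{cases} x&\hbox{if } v_i=1,\\ o&\hbox{if } v_i=0.\end{cases}
$$
The images $Q_v=j_v(\RP^n)$ are pairwise disjoint, since $o\notin\RP^n$. They are orientable,
since $n$ is odd. Throughout, the index $v$ ranges over the $2^n-1$ nonzero elements of $V$.

\begin{lem}\label{polar}
For any choice of orientations,
$$
j_*[T^n]=\sum_v j_{v*}[\RP^n]\qquad\hbox{in } H_n(P).
$$
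\end{lem}

\begin{proof}
For $0<k\le n$, the group $H_k(\RP^{n+1})$ is $0$ or $\ZZ/2$. By the (split) K\"unneth formula,
$2H_n(P)=0$. So $H_n(P)$ injects into $H_n(P;\ZZ/2)$, and it suffices to evaluate both sides
on a basis of $H^n(P;\ZZ/2)$.

Let $x_i$ be the pullback by $p_i$ of the generator of $H^1(\RP^{n+1};\ZZ/2)$. The monomials
$x^a=x_1^{a_1}\cdots x_n^{a_n}$ of degree $n$ form such a basis. On the torus, $x^a$ takes the value
$1$ if $a=(1,\dots,1)$ and $0$ otherwise. Put $J=\{i: a_i>0\}$. On $Q_v$, the monomial $x^a$ takes
the value $1$ exactly when $v_i=1$ for all $i\in J$. There are $2^{n-|J|}$ such vectors $v$, all
nonzero. This number is odd exactly when $|J|=n$, that is, when $a=(1,\dots,1)$.
\end{proof}

\section{Singular metrics}\label{sing}

\subsection{A metric on the ambient space}

The product metric of $P$ stretches $Q_v$ by the square root of the number of nonzero
coordinates of $v$. We replace it by a metric for which all the $Q_v$ have the same size.

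\begin{lem}\label{ambient}
For every $\lambda>1$ there is a smooth Riemannian metric $G$ on $P$ such that
\begin{enumerate}
\item[(a)] $G\ge p_i^*h$ for every $i$;
\item[(b)] $j_v^*G=\lambda^2h$ for every $v$;
\item[(c)] $\mathrm{dist}_G(Q_v,Q_w)\ge2\pi$ whenever $v\ne w$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $(\RP^{n+1},h)$ isometrically in a Euclidean space, for instance by a multiple of the
Veronese map. The $p_i$ become vector-valued functions, with $p_i^*h=|dp_i|^2$. Let
$C=\lambda^2/(\lambda^2-1)$, so that
$$
|\xi+\zeta|^2\le\lambda^2|\xi|^2+C|\zeta|^2
$$
for all vectors $\xi,\zeta$. For each $v$, choose an index $k$ with $v_k=1$ and set
$$
G_v=\lambda^2|dp_k|^2+C\sum_{i:\,v_i=1}|dp_i-dp_k|^2+\sum_{i:\,v_i=0}|dp_i|^2.
$$
Then $G_v\ge|dp_i|^2$ on all of $P$ for every $i$, and $j_v^*G_v=\lambda^2h$.

Take a smooth partition of unity $(\chi_v)$ on $P$ with $\chi_v=1$ near $Q_v$, and put
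$$
G=\sum_v\chi_vG_v+4\pi^2\sum_v (d\chi_v)^2.
$$
Property (a) holds, and it implies that $G$ is positive definite. Near $Q_v$ we have $G=G_v$,
which gives (b). The function $2\pi\chi_v$ is $1$-Lipschitz for $G$, equals $2\pi$ on $Q_v$ and
vanishes on $Q_w$. This gives (c).
\end{proof}

\subsection{Deforming the torus}

Write $T^n=\RR^n/\ZZ^n$ and $\Omega=[0,1]^n$. Choose $2^n-1$ disjoint closed Euclidean balls $D_v$
in the interior of $\Omega$. Identify each $D_v$ with a closed hemisphere of $S^n$ by a
diffeomorphism, and let
$$
c_v:(D_v,\partial D_v)\longrightarrow(\RP^n,\RP^{n-1})
$$
be the quotient map. It is smooth, and maps the interior of $D_v$ diffeomorphically onto
$\RP^n\setminus\RP^{n-1}$. Let $W$ be the complement in $T^n$ of the interiors of the $D_v$.

\begin{prop}\label{deform}
There is a Lipschitz map $F:T^n\to P$ such that
\begin{enumerate}
\item[(i)] $F_*:\ZZ^n\to V$ is reduction mod $2$;
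\item[(ii)] $F=j_v\circ c_v$ on $D_v$, for every $v$;
\item[(iii)] $dF$ has rank at most $n-1$ almost everywhere on $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth triangulation of $P$ in which the disjoint closed submanifolds $j_v(\RP^{n-1})$
are subcomplexes. Let $K$ be its $(n-1)$-skeleton. The universal cover $\tilde P=(S^{n+1})^n$ is
$n$-connected, so its $(n-1)$-skeleton $\tilde K$ is $(n-2)$-connected. Since $n\ge3$, the
Hurewicz theorem gives
$$
A:=H_{n-1}(\tilde K)\cong\pi_{n-1}(\tilde K).
$$
Let $t_1,\dots,t_n$ be the standard generators of $V$, acting by deck transformations. The
elements $t_i-1$ generate the augmentation ideal $I$ of the commutative ring $\ZZ[V]$.

\medskip
\emph{1) A relation in $A$.}
Let $\Sigma$ be the image of $\partial\Omega$ in $T^n$. It is the $(n-1)$-skeleton of the product
cell structure. By cellular approximation, $j$ is homotopic to a map $f$ with $f(\Sigma)\subset K$.
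Choose a lift $\tilde f:\RR^n\to\tilde P$. It satisfies $\tilde f(x+e_i)=t_i\tilde f(x)$, where
$(e_i)$ is the standard basis. Choose also lifts $\tilde f_v:D_v\to\tilde P$ of the maps
$j_v\circ c_v$, and consider
$$
z=\tilde f_*[\Omega,\partial\Omega]-\sum_v\tilde f_{v*}[D_v,\partial D_v]\ \in\ H_n(\tilde P,\tilde K).
$$
The projection of $z$ to $H_n(P,K)$ is the image of $j_*[T^n]-\sum_v j_{v*}[\RP^n]$, for suitable
orientations. It vanishes by Lemma~\ref{polar}.

If $C_*$ is the simplicial chain complex of $\tilde P$, that of $P$ is $C_*/IC_*$. Hence
$$
H_n(\tilde P,\tilde K)=C_n/\partial C_{n+1},\qquad
H_n(P,K)=C_n/(\partial C_{n+1}+IC_n),
$$
and therefore $z\in I\cdot H_n(\tilde P,\tilde K)$. The boundary homomorphism to $A$ is
$V$-equivariant. So there are $\beta_1,\dots,\beta_n\in A$ with
\begin{equation}\label{rel}
\tilde f_*[\partial\Omega]-\sum_v\tilde f_{v*}[\partial D_v]=\sum_{i=1}^n(t_i-1)\beta_i.
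\end{equation}

\emph{2) Correction on the faces.}
Let $E_i$ and $E_i'$ be the faces of $\Omega$ on which the $i$-th coordinate is $0$ and $1$
respectively. Orient $E_i'$ as part of $\partial\Omega$, and $E_i$ by translation. Then
$\partial\Omega=\sum_i(E_i'-E_i)$.

Inside a small $(n-1)$-disc in the interior of $E_i$, modify $\tilde f|_{\partial\Omega}$ by adding
a sphere of $\tilde K$ that represents $-\beta_i$. Make the corresponding modification on $E_i'$,
so that the new map $\tilde f':\partial\Omega\to\tilde K$ still satisfies
$\tilde f'(x+e_i)=t_i\tilde f'(x)$ for $x\in E_i$. These two modifications change the class of
$\partial\Omega$ by $-(t_i-1)\beta_i$. After doing this for all $i$, relation (\ref{rel}) becomes
\begin{equation}\label{rel2}
\tilde f'_*[\partial\Omega]=\sum_v\tilde f_{v*}[\partial D_v].
\end{equation}
The map $\tilde f'$ descends to a map $\Sigma\to K$. This map agrees with $f$ on the $1$-skeleton
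of the torus, because the faces have dimension $n-1\ge2$.

\medskip
\emph{3) Extension.}
Let $\Omega'$ be the cube with the interiors of the $D_v$ removed. Together, $\tilde f'$ and the
$\tilde f_v$ define a map $\partial\Omega'\to\tilde K$. As $\tilde K$ is $(n-2)$-connected, the only
obstruction to extending it over $\Omega'$ lies in $H^n(\Omega',\partial\Omega';A)\cong A$.
This obstruction is the image of $[\partial\Omega']$, which is zero by (\ref{rel2}).

Extend, fill in the balls with the $\tilde f_v$, and project to $P$. We obtain a continuous map
$F_0:T^n\to P$ that satisfies (ii) and sends $W$ into $K$. It satisfies (i) because it agrees with
$f$ on the $1$-skeleton.

\medskip
\emph{4) Regularity.}
A smooth triangulation of a compact manifold is bi-Lipschitz, and a subcomplex is a piecewise
linear retract of a neighbourhood. So there is a Lipschitz retraction $r$ of a neighbourhood of
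$K$ onto $K$. The map $F_0|_{\partial W}$ is smooth as a map to $P$. We can thus approximate
$F_0|_W$ uniformly by a smooth map $F_1:W\to P$ with the same boundary values.
Set $F=r\circ F_1$ on $W$ and $F=F_0$ on the balls.

This map is Lipschitz and satisfies (ii). If the approximation is close enough, it is homotopic to
$F_0$, which gives (i). Finally $F(W)\subset K$ has zero $n$-dimensional Hausdorff measure, and
(iii) follows from the area formula.
\end{proof}

Our singular metric is $F^*G$. It is a bounded measurable field of nonnegative quadratic forms
on $T^n$. Let $\mu=\sqrt{\det F^*G}\;dx$ be its volume measure.

\begin{cor}\label{measure}
We have $F_*\mu=\lambda^n\sum_v j_{v*}(\vol_h)$. In particular $\mu(T^n)=\lambda^n(2^n-1)\nu_n$.
\end{cor}

\begin{proof}
By (iii), $\mu(W)=0$. By (ii) and (b), $F^*G=\lambda^2c_v^*h$ in the interior of $D_v$.
\end{proof}

\section{End of the proof}

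\subsection{Comparison with the flat case}\label{compare}

\begin{lem}\label{numbers}
We have $L_n>\gamma_n^{n/2}$ for odd $n\ge53$ and for even $n\ge74$. For all sufficiently large
$n$, we have $L_n>(1.18)^n\gamma_n^{n/2}$.
\end{lem}

\begin{proof}
Put $q=\pi^2/8=1.2337\ldots$, and note that $L_n>\frac12(\pi/4)^m\,m!$.

Let $n=2m+1$. By logarithmic convexity, $\Gamma(m+\frac32)\le m!\sqrt{m+1}$. Hence
$$
\frac{L_n}{B_n}>\sqrt{\frac\pi8}\;\frac{q^m}{(m+\frac32)\sqrt{m+1}}.
$$
For $m=26$ we have $\sqrt{\pi/8}\,q^{26}>147$, while $27.5\sqrt{27}<143$.

Let $n=2m+2$. Then $B_n=(2/\pi)^{m+1}(m+2)!$, and
$$
\frac{L_n}{B_n}>\frac\pi4\;\frac{q^m}{(m+1)(m+2)}.
$$
For $m=36$ we have $\frac\pi4q^{36}>1500$, while $37\cdot38=1406$.

When $m\ge26$ increases by $1$, each of the two denominators is multiplied by at most
$(m+3)/(m+1)\le29/27<q$. Both lower bounds therefore increase, and the first assertion follows
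from (\ref{blich}).

By Stirling's formula,
$$
L_n^{2/n}\sim\frac{\pi^2}{4}\cdot\frac{n}{2\pi e}.
$$
Since $\pi^2/4>1.75\cdot(1.18)^2$, the second assertion follows from (\ref{KL}).
\end{proof}

The table gives rounded values of $\sys_2^2/\vol^{2/n}$. The middle column is Blichfeldt's upper
bound for flat metrics, and the last one is the value approached by our construction.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
$n$ & flat: at most $B_n^{2/n}$ & singular: $L_n^{2/n}$\\
\hline
$53$ & $7.747$ & $7.757$\\
$74$ & $10.29$ & $10.31$\\
$101$ & $13.54$ & $14.69$\\
$201$ & $25.45$ & $29.14$\\
\hline
\end{tabular}
\end{center}

\subsection{Passing to smooth metrics}\label{smooth}

The tensor $F^*G$ is degenerate and need not be continuous. We therefore smooth the map $F$
rather than the metric.

\begin{prop}\label{metric}
Let $n\ge3$ be odd and let $\epsilon>0$. There is a smooth metric $g$ on $T^n$ such that
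$$
\sys_2(g)\ge\pi,\qquad \vol(g)\le(2^n-1)\nu_n+\epsilon,
$$
and every ball of radius $R\le\pi/2$ has volume at most $b_n(R)+\epsilon$.
\end{prop}

\begin{proof}
Fix $\lambda>1$, and take $G$ and $F$ as in Section~\ref{sing}. Embed $P$ in a Euclidean space, and
let $\Pi$ be the smooth projection of a tubular neighbourhood onto $P$. Let $\rho_\delta$ be a
standard mollifier on $T^n$, and $g_0$ the standard flat metric. For small $\delta>0$, set
$$
F_\delta=\Pi\circ(F*\rho_\delta),\qquad g_\delta=F_\delta^*G+\delta g_0.
$$
Then $g_\delta$ is a smooth Riemannian metric, and $F_\delta:(T^n,g_\delta)\to(P,G)$ is
$1$-Lipschitz. The uniform distance $\eta$ between $F_\delta$ and $F$, measured with $G$, tends to
$0$ with $\delta$. In particular $F_\delta$ is homotopic to $F$ for small $\delta$.

\medskip
\emph{Systole.} Let $c$ be a closed curve whose class is not in $2\ZZ^n$. Some coordinate of this
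class, say the $i$-th, is odd. By (i), the curve $p_i\circ F_\delta\circ c$ is not contractible in
$\RP^{n+1}$, so its length is at least $\pi$. By (a), the map $p_i\circ F_\delta$ is $1$-Lipschitz.
Hence $\sys_2(g_\delta)\ge\pi$.

\medskip
\emph{Volume.} The differentials $dF_\delta$ are uniformly bounded and converge to $dF$ almost
everywhere. By dominated convergence,
$$
\tau:=\big\|\sqrt{\det g_\delta}-\sqrt{\det F^*G}\,\big\|_{L^1(T^n)}\longrightarrow0
\qquad\hbox{as }\delta\to0.
$$
Every measurable set $X$ satisfies $\vol_{g_\delta}(X)\le\mu(X)+\tau$. By Corollary~\ref{measure},
$$
\vol(g_\delta)\le\lambda^n(2^n-1)\nu_n+\tau.
$$

\emph{Balls.} Let $X$ be a $g_\delta$-ball of radius $R\le\pi/2$, and suppose $\eta<\pi/2$. Then
$F(X)$ lies in a $G$-ball $Y$ of radius $R+\eta<\pi$. By (c), $Y$ meets at most one $Q_v$. If it
meets none, $\mu(X)=0$. Otherwise choose $k$ with $v_k=1$. By (a), the set $j_v^{-1}(Y)$ is contained
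in the intersection of $\RP^n$ with a ball of radius $R+\eta$ of $\RP^{n+1}$.

Such an intersection lies in a ball of $\RP^n$ of the same radius. Indeed, represent the centre by
a unit vector $y\in\RR^{n+2}$. Let $y'$ be its normalized orthogonal projection to $\RR^{n+1}$, or
any unit vector of $\RR^{n+1}$ if the projection is zero. Then
$|\langle y',u\rangle|\ge|\langle y,u\rangle|$ for all $u\in\RR^{n+1}$.
Corollary~\ref{measure} now gives
$$
\vol_{g_\delta}(X)\le\lambda^n\,b_n(R+\eta)+\tau.
$$

It remains to choose $\lambda$ close to $1$, and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{balls}]
For odd $n$, Proposition~\ref{metric} gives $S_n\ge L_n$. It also gives Theorem~\ref{balls},
since $b_n(R)<\omega_nR^n$.

For even $n\ge4$, take the product of the metric of Proposition~\ref{metric} on $T^{n-1}$ with a
circle of length $\pi$. A closed curve that is nonzero mod $2$ has the same property in one of the
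two factors, so $\sys_2\ge\pi$. The volume is multiplied by $\pi$. Hence $S_n\ge L_{n-1}=L_n$.
By Fubini's theorem, a ball of radius $R<\pi/2$ in the product has volume at most
$$
\int_{-R}^{R}b_{n-1}\big(\sqrt{R^2-t^2}\big)\,dt+\pi\epsilon.
$$
The integral is strictly less than $\omega_nR^n$, so Theorem~\ref{balls} follows for small
$\epsilon$.

The remaining assertions of Theorem~\ref{main} follow from Lemma~\ref{numbers}.
\end{proof}

\section{Further remarks}

The number $2^n-1$ cannot be lowered by a better choice of projective spaces. The mod $2$ homology
class of a map $\RP^n\to P$ depends only on the image $v\in V$ of the generator of
$\pi_1(\RP^n)$, and it vanishes if $v=0$. Choose one monomial of degree $n$ for each nonempty support
$J$. By the proof of Lemma~\ref{polar}, the matrix of values of these monomials on the $Q_v$ is
unitriangular for the inclusion order. So the classes $[Q_v]$ are linearly independent mod $2$,
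and each of them has to occur.

The metrics of Theorem~\ref{main} that beat the flat ones are not conformal to a flat metric.
Indeed, Loewner's averaging argument, applied to the translates of a shortest closed geodesic
of a flat torus, proves (\ref{loewner}) for $\sys_2$ throughout its conformal class.

Our examples also separate two notions of systole. The stable systole satisfies (\ref{loewner}).
So for large $n$, and $\epsilon$ small enough, the metrics constructed here have a primitive class
$a\in\ZZ^n$ of stable norm less than $\sys_2(g)/1.18$. Yet every loop in the class $a$ itself has
length at least $\sys_2(g)$.

The argument needs the $2$-torsion of $V$. Every map $\RP^n\to T^n$ is null-homotopic, so
Lemma~\ref{polar} has no counterpart for the group $\ZZ^n$. This is why the homotopical systole is
out of its reach. Even for $\sys_2$, we have not treated the dimensions below the thresholds of
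Theorem~\ref{main}. Nor do we know whether the bound
$$
\liminf_{n\to\infty}\frac{S_n^{2/n}}{n}\ \ge\ \frac{\pi}{8e}
$$
is sharp.

\end{document}
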